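\documentclass[preprint]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[british]{babel}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\dv}{\operatorname{div}}

\theoremstyle{plain}
\newtheorem{MainTheo}{Theorem}
\newtheorem{MainCor}[MainTheo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\begin{frontmatter}
\title{Partial spreads of Hermitian surfaces of odd order}
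\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a partial spread of the Hermitian surface $\cH(3,q^2)$ has $O(q^2)$ lines, uniformly over all odd prime powers $q$. This determines the order of magnitude of the largest partial spreads in odd characteristic. As a consequence, a partial ovoid of the elliptic quadric $\cQ^-(2n+1,q)$, with $q$ odd, has $O(q^n)$ points. The proof attaches a foliation of the Fermat surface of degree $q+1$ to a large partial spread and then describes that foliation by forms of small degree.
\end{abstract}
\end{frontmatter}

\section{Introduction}

Let $q$ be a power of a prime $p$ and let $\cH(3,q^2)$ be the Hermitian surface of $\PG(3,q^2)$, with equation
\begin{equation}\label{fermat}
x_0^{q+1}+x_1^{q+1}+x_2^{q+1}+x_3^{q+1}=0.
\end{equation}
It has $(q^2+1)(q^3+1)$ points and contains $(q+1)(q^3+1)$ lines. These form a generalized quadrangle of order $(q^2,q)$, whose dual is the elliptic quadric $\cQ^-(5,q)$.

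\begin{definition}
A \emph{partial spread} of $\cH(3,q^2)$ is a set of pairwise disjoint lines of the surface. We write $\mu(q)$ for the largest size of such a set. A \emph{partial ovoid} of a polar space is a set of pairwise non-collinear points.
\end{definition}

By duality, $\mu(q)$ is also the largest size of a partial ovoid of $\cQ^-(5,q)$. Counting points gives $\mu(q)\leq q^3+1$, while all known constructions have size quadratic in $q$. The order of magnitude of $\mu(q)$ has long been unknown; see \cite{DKMS,ISX,BDKNPR}. We shall determine it for odd $q$.

\subsection{A survey of earlier bounds}

Partial spreads with $q^2+1$ lines exist for every $q$ (Aguglia, Cossidente and Ebert \cite{ACE}). A construction going back to Thas gives $(3q^2-q+2)/2$ lines; see Coolsaet \cite{Cool} and Brosowsky et al.\ \cite{BDKNPR}.

In the other direction, De Beule, Klein, Metsch and Storme \cite{DKMS} proved that $\mu(q)\leq (q^3+q+2)/2$. By a $p$-rank argument, Ihringer, Sin and Xiang \cite{ISX} obtained
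\[\mu(p^h)\leq\left(\frac{2p^3+p}{3}\right)^h+1.\]
For $p=3$ this is about $q^{2.68}$, and the exponent tends to $3$ as $p$ grows. The analogous problem for $\cH(2n-1,q^2)$ is solved when $n$ is odd, the maximum being $q^n+1$ (Vanhove \cite{Van}).

Over the complex numbers, a smooth surface of degree $d\geq4$ in $\PP^3$ contains at most $2d(d-2)$ pairwise disjoint lines (Miyaoka \cite{Miy}). That bound rests on a logarithmic Bogomolov--Miyaoka--Yau inequality, which can fail in positive characteristic.

\subsection{The main results}

\begin{MainTheo}\label{main}
There is an absolute constant $C$ such that $\mu(q)\leq Cq^2$ for every odd prime power $q$. Hence $\mu(q)=\Theta(q^2)$ for odd $q$.
\end{MainTheo}

\begin{MainCor}\label{cor}
Let $q$ be odd and $n\geq2$. With $C$ as above, every partial ovoid of $\cQ^-(2n+1,q)$ has at most $\frac43Cq^n$ points.
\end{MainCor}

The constant $C$ does not depend on the characteristic. We argue by contradiction and obtain no numerical value for it. The case of even $q$ is not covered; see Section~\ref{last}.

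The proof takes place on the surface $X$ defined by \eqref{fermat} over an algebraic closure of $\FF_p$. If there are many more than $q^2$ disjoint lines, then Bogomolov's inequality yields a foliation of $X$ tangent to almost all of them. We show that its tangent lines either lie in a family of planes of small degree, or touch a family of conics whose coefficients are Frobenius powers. In each case almost every line must carry many singular points of the foliation, all lying on one curve of small degree. Disjoint lines cannot share these points, and this gives the bound.

Several ingredients are borrowed. The use of logarithmic tangent bundles follows Miyaoka \cite{Miy}, and the treatment of instability under Frobenius follows Shepherd-Barron \cite{SB} and Langer \cite{Lan}. Our Wronskians are those of St\"ohr and Voloch \cite{SV}. Lemma~\ref{height} is a variant of the inflection divisor of a foliation \cite{Per}, and Lemma~\ref{smallmap} adapts Lazarsfeld's method for pencils on curves \cite{Laz}. Lewko's incidence theorem over arbitrary fields \cite{Lew} is similar in spirit, although we do not use it.

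\paragraph{Structure of the paper}
Section~\ref{prel} collects general facts on foliations and divisors of $X$. In Section~\ref{reduction} we construct the foliation and reduce Theorem~\ref{main} to two cases, which are excluded in Sections~\ref{linear} and~\ref{conic}. Corollary~\ref{cor} is proved in Section~\ref{last}.

\section{Preliminaries}\label{prel}

From now on $p$ is odd, $\FF$ is an algebraic closure of $\FF_p$, $V:=\FF^4$ and $d:=q+1$. Let $X\subset\PP^3$ be the smooth surface \eqref{fermat}, $K$ its function field and $H$ a plane section. For a divisor $\Gamma$ put $\deg\Gamma:=\Gamma\cdot H$. Recall that $K_X=(d-4)H$, that $c_2(X)=d(d^2-4d+6)$, and that $L^2=2-d$ for each line $L\subset X$. Moreover $H^1(X,\cO(m))=0$, and every section of $\cO_X(m)$ is the restriction of a form. An identity between forms of degree less than $d$ holds on $\PP^3$ as soon as it holds on $X$.

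A vector, covector or tensor \emph{of degree $k$} is one whose coordinates are forms of degree $k$ in $x$. It is \emph{primitive} if they have no common factor. We write $A^{(r)}$ for the result of raising all coordinates of $A$ to the $r$-th power, $\partial_w$ for $\sum_i w_i\partial_i$, and $\iota$ for contraction. We identify $\bigwedge^iV$ with $\bigwedge^{4-i}V^*$.

For a divisor $t$ of $q$ let $x^t$ be the covector $(x_0^t,\dots,x_3^t)$, and let $\cK_t\subset V\otimes\cO$ be its kernel, on $\PP^3$ or on $X$. The tangent plane to $X$ at $x$ is $x^q$, so $T_X(-1)=\cK_q/\cO(-1)$. If $q=rt$ and $L\subset X$ is a line, then the line $L'$ with $L'^{(r)}=L$ lies in the plane $x^t$ for every $x\in L$.

\begin{lemma}\label{elem}
Let $E\subset X$ be an irreducible curve.
\begin{enumerate}[(a)]
\item The ratios $x_i/x_j$ are not all $p$-th powers in $\FF(E)$.
\item If $G(x;\pi)\neq0$ has bidegree $(k,e)$, with $k<t$ and $k+et<d$, then $G(x;x^t)\neq0$ on $X$.
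\item Let $f$ be a form of degree less than $q$. If $f|_X$ vanishes to order $m$ along $E$, then each $\partial_if|_X$ vanishes to order at least $m-1$ along $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ratios in (a) generate $\FF(E)$. In (b), distinct monomials stay distinct after the substitution. For (c), let $n$ be the multiplicity of $f$ along $E$ in $\PP^3$; it suffices to show that $n\geq m$. Otherwise the $n$-th Taylor term $f_n(x;w)$, which is non-zero on $E$, vanishes on the tangent planes of $X$ along $E$. Then it is divisible by $x^q(w)$. The coefficients of the quotient are sections of $\cO_E(\deg f-n-q)$, hence zero.
\end{proof}

\subsection{Foliations}

A \emph{foliation} $\cF$ is a saturated invertible subsheaf of $T_X$. We write it as $\cO(2H-M)$ and denote by $v$ a local generator, lifted to $V$. The tangent line $\ell=x\wedge v$ is then a section of $\bigwedge^2V\otimes\cO(M)$. It vanishes exactly on the finite singular scheme $Z$ of $\cF$. So $M$ is nef, and a general Pl\"ucker coordinate of $\ell$ cuts out a curve of class $M$ which contains $Z$ and has no component in common with any given curve.

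Put $W:=qH-M$. The equation of $\ell$ in the tangent plane is a map $\lambda\colon\cK_q\to\cO(-W)$, onto outside $Z$. The $1$-form $\lambda(dx)$ embeds the conormal sheaf $\cO(W-H)$ in $\Omega_X$. A line $L\subset X$ is \emph{invariant} if $\ell(x)=L$ for $x\in L\setminus Z$. Finally, put
\[\delta(\cF):=M^2-\operatorname{length}Z.\]

\begin{lemma}\label{delta}
We have $\delta(\cF)=d(\deg M-q^2-1)\geq0$. Every invertible subsheaf of $\Omega_X$ has negative degree. If a non-zero section of $(\Sym^e\Omega_X)(m)$ vanishes on distinct foliations $\cF_1,\dots,\cF_s$, then $\sum_i\delta(\cF_i)\leq md^2$.
\end{lemma}
\begin{proof}
The bundle $\cK_q$ has $c_2=q^2d$, and it has a filtration with factors $\cO(-H)$, $\cO(H-M)$ and $I_Z(-W)$. This gives the formula. Intersecting two general Pl\"ucker coordinates gives $\delta(\cF)\geq0$. Hence $\deg(W-H)\leq-2$, which proves the second claim.

Let $\zeta$ be the Pl\"ucker class on the threefold of tangent directions of $X$. It is nef. From the Chern classes of $\Omega_X(2)$ we get $\zeta^3=2d^2-2d$, and $\zeta^2\cdot\Gamma=d\deg\Gamma$ for $\Gamma$ pulled back from $X$. The graph of $\cF$ has class $\zeta+M-dH$, and its product with $\zeta^2$ is $\delta(\cF)$. The given section has class $e\zeta+(m-2e)H$, and its product with $\zeta^2$ is at most $md^2$.
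\end{proof}

In an affine chart the point $x+\tau v$ satisfies \eqref{fermat} modulo $\tau^q$. So the substitution $x\mapsto x+\tau v$ defines a homomorphism $T_\tau\colon K\to K[\tau]/(\tau^q)$.

\begin{definition}
The \emph{height} of $\cF$ is the largest $r\leq q$ such that $T_\tau$ fixes the ratios of the coordinates of $\ell$ modulo $\tau^r$.
\end{definition}

\begin{lemma}\label{height}
The height $r$ is a power of $p$. If $r<q$, then $\cF$ has at most $(r+2)\deg M$ invariant lines, and
\begin{equation}\label{lower}
(r+1)\,\delta(\cF)\geq d\deg M-M^2.
\end{equation}
\end{lemma}
\begin{proof}
Let $r<q$. Scale the affine vector $v$ so that one coordinate is $1$. Then $T_\tau v=v+\tau^ru+\cdots$ with $u\neq0$. Modulo $(\sigma,\tau)^{r+1}$ the maps $T_\sigma T_\tau$ and $T_{\sigma+\tau}$ agree on the coordinates, hence on $K$. Applying them to $v$ gives $\sigma^r+\tau^r=(\sigma+\tau)^r$. So $r$ is a power of $p$.

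Now let $v$ be a regular local generator of $\cF$, and let $R\neq0$ be the coefficient of $\tau^r$ in $v\wedge T_\tau v$. It lies in $\bigwedge^2T_X$ and does not depend on the affine chart. It is multiplied by $f^{r+2}$ when $v$ is replaced by $fv$. So $R$ is a global section of class $(r+2)(M-2H)-K_X$. It vanishes on every invariant line, which bounds their number.

The components of $v$ generate $I_Z$, so $R\in I_Z^{r+1}$. The ideal $I_Z$ is locally generated by two elements, so it becomes invertible on the curve cut out by a general Pl\"ucker coordinate. Intersecting $\dv R$ with that curve gives
\[(r+2)M^2-(2r+d)\deg M\geq(r+1)\operatorname{length}Z,\]
and \eqref{lower} follows.
\end{proof}

Let now $q=rt$, where $r>1$ does not exceed the height of $\cF$. In $\cK_q$ we only use local frames which are $q$-th powers of frames of $\cK_1$. Near a point outside $Z$ write $\lambda=(1,\lambda_1,\lambda_2)$ and $x=(\xi_0,\xi_1,\xi_2)$ in such a frame. Then $d\lambda_i(v)=0$, and differentiating $\lambda(x)=0$ gives
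\begin{equation}\label{immersion}
\xi_1d\lambda_1+\xi_2d\lambda_2=-\lambda(dx).
\end{equation}
So one of $\lambda_1,\lambda_2$ is a function $y$ such that $dy$ generates the conormal sheaf.

Complete $dy$ to a local basis $du,dy$ of $\Omega_X$. The local ring $\cO$ is free over $\cO^r$, with basis $u^iy^j$ for $0\leq i,j<r$. The fields between $K^r(y)$ and $K$ are the fields $K^r(y,u^{p^i})$, and $T_\tau$ moves $u^{p^i}$ modulo $\tau^r$ whenever $p^i<r$. Hence the fixed field of $T_\tau$ modulo $\tau^r$ is $K^r(y)$. In particular,
\begin{equation}\label{degr}
\lambda_1,\lambda_2\in\cO^r[y]\qquad\text{and}\qquad[K^r(\lambda_1,\lambda_2):K^r]=r.
\end{equation}
A \emph{relation} of degree $j$ is a rational section $\Phi$ of $\Sym^j\cK_t$ such that $\Phi^{(r)}(\lambda)=0$.

\begin{lemma}\label{wronski}
Let $\cE$ be the torsion-free quotient of $\Sym^j\cK_t$ by the relations of degree $j$, and let $n$ be its rank. For some integer $S\geq\binom n2$ the following class is effective:
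\begin{equation}\label{wr}
S(W-H)-njW-r\,c_1(\cE).
\end{equation}
\end{lemma}
\begin{proof}
Work outside a finite set. Evaluating the $r$-th power of a local basis of $\cE$ at $\lambda$ gives $f_1,\dots,f_n\in\cO^r[y]$, linearly independent over $K^r$. The Hasse derivatives $D_y^{(i)}$, for $i<r$, act $\cO^r$-linearly on $\cO^r[y]$. They span $\operatorname{End}_{K^r}K^r(y)$ over $K^r(y)$. So there is a lexicographically least sequence $\epsilon_1<\dots<\epsilon_n$ with $\det(D_y^{(\epsilon_a)}f_b)\neq0$. Put $S:=\sum_a\epsilon_a$.

By minimality, terms of lower order drop out of this determinant, as in \cite[\S1]{SV}. A change of $y$ therefore multiplies it by the $S$-th power of the ratio of the differentials. A change in the normalization of $\lambda$ multiplies it by the $nj$-th power of the scaling factor. A change of basis of $\cE$ multiplies it by the $r$-th power of the determinant of that change. So these regular functions glue to a section of class \eqref{wr}.
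\end{proof}

\subsection{Divisors and maps of small degree}

Henceforth all objects depend on the index of a sequence along which $q\to\infty$; the prime $p$ may vary. The symbols $O$, $o$ and $\sim$ refer to this sequence, and we pass to subsequences without comment.

We use Bogomolov's inequality in the following form \cite[Theorem 3.2]{Lan}. Let $\cE$ be a torsion-free sheaf of rank two on a smooth projective $n$-fold, and let $P$ be ample. If $\cE$ and all its Frobenius pull-backs are slope semistable for $P$, then $(c_1^2-4c_2)\cdot P^{n-2}\leq0$. On $\PP^3$, semistability of $\cE$ suffices \cite{MR}.

\begin{lemma}\label{smallmap}
Let $s_0,\dots,s_m$ be boundedly many sections of $\cO_X(\Gamma)$ with no common curve of zeros, where $\deg\Gamma=o(d^2)$. Then $(s_0:\dots:s_m)$ is given by forms of some degree $k\leq2\deg\Gamma/d$, and the class $kH-\Gamma$ is effective of degree at most $k^2$.
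\end{lemma}
\begin{proof}
The case $m=0$ is trivial. If $m=1$, the kernel $\cE$ of $\cO_{\PP^3}^2\to\cO_X(\Gamma)$ is reflexive, with $c_1=-d$ and $c_2=\deg\Gamma$. It violates Bogomolov's inequality, so it has a saturated subsheaf $\cO(-k)$ with $0\leq k<d/2$. This provides the two forms. The estimates follow from $0\leq c_2(\cE(k))=\deg\Gamma-kd+k^2$.

In general, take a general basis $s_0,\dots,s_m$ of the span. Each $s_i/s_0$ is the restriction of a rational function $g_i$ of degree $o(d)$ on $\PP^3$. Two such functions coincide if they agree on $X$. The reduced denominator of a general combination $\sum a_ig_i$ is a common denominator of the $g_i$. Now apply the case $m=1$ to $s_0$ and $\sum a_is_i$.
\end{proof}

By the Hodge index theorem, $\|\Gamma\|^2:=2(\deg\Gamma)^2/d-\Gamma^2$ defines a Euclidean norm on real numerical classes, and $|\Gamma\cdot\Gamma'|\leq\|\Gamma\|\,\|\Gamma'\|$. We call $\Gamma$ \emph{negligible} if $\|\Gamma\|^2=o(d^3)$.

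\begin{lemma}\label{negl}
\begin{enumerate}[(a)]
\item An effective real divisor of degree $o(d^2)$ with all coefficients at most $1$ is negligible.
\item If an integral divisor $\Gamma$ is negligible, then the class $\Gamma+kH$ is effective for some $k=o(d)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By adjunction, $E^2\geq-d\deg E$ for each irreducible curve $E$. This gives (a).

For (b) we use Noether's theorem \cite[Theorem 2.1]{Har}: on a smooth plane curve of degree $d$, a line bundle of degree at most $md$, with $0\leq m\leq d-3$, has at most $\binom{m+2}2$ independent sections. By repeated restriction to a plane section, a line bundle of degree at most $md$ on $X$ has at most $\binom{m+3}3$. Fix $0<\kappa<1$ and let $k\sim\kappa d$. Riemann--Roch and Serre duality give
\[h^0(\Gamma+kH)\geq\Bigl(\frac16+\frac{\kappa(\kappa-1)}2-\frac{(1-\kappa)^3}6-o(1)\Bigr)d^3=\Bigl(\frac{\kappa^3}6-o(1)\Bigr)d^3.\]
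As $\kappa$ is arbitrary, (b) follows.
\end{proof}

\section{The foliation of a large partial spread}\label{reduction}

Suppose that Theorem~\ref{main} is false. Then there is a sequence of partial spreads $\cS$ whose sizes $N$ satisfy $N/d^2\to\infty$, and necessarily $q\to\infty$. After deleting lines we may also assume $N=o(d^3)$. The lines remain disjoint over $\FF$. By \emph{almost all} lines we mean all but $o(N)$ members of $\cS$; a set of lines is \emph{large} if its size is at least a fixed positive multiple of $N$. We shall constantly use the following observation.
\begin{enumerate}
\item[(V)] A section of a line bundle of degree $O(d^2)$ which vanishes on a large set of lines is zero.
\end{enumerate}

\subsection{Construction of the foliation}

\begin{theorem}\label{exist}
There is a foliation $\cF$ with $\deg M\sim d^2$ and $M^2=o(d^3)$, such that almost all lines $L$ are invariant and satisfy $M\cdot L\leq q/2$. Its height $r$ tends to infinity.
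\end{theorem}
\begin{proof}
Let $D$ be the sum of the lines of $\cS$ and put $P:=dH+D$. As $P\cdot L=2$ for $L\in\cS$ and $P^2=d^3+(d+2)N$, the divisor $P$ is ample. The bundle $\cT:=T_X(-\log D)$ has $c_1=4H-P$ and $c_2=c_2(X)-2N$. Hence
\[c_1^2-4c_2=(d+2)N-O(d^3)>0.\]
So some Frobenius pull-back of $\cT$ is unstable for $P$. Take the first one, and let $\xi$ be the class of its maximal destabilizing subsheaf minus the class of the quotient. Then $\xi^2>0$ and $\xi\cdot P>0$, whence $\deg\xi>0$. If a pull-back were really needed, the subsheaf would not descend, and the canonical connection would give a non-zero map $\cO(\xi)\to\Omega_X$. This contradicts Lemma~\ref{delta}.

Thus $\cT$ has a saturated subsheaf $\cO(-G)$ such that
\begin{equation}\label{bog}
\theta:=G\cdot P<P^2/2,\qquad \theta-4\deg G-G^2\leq c_2(\cT)\leq d^3.
\end{equation}
Its saturation in $T_X$ is a foliation with $M=G-D_1+2H$, where $D_1$ is the sum of the $N_1$ non-invariant lines of $\cS$. The sequence $0\to\cO_L\to\cT|_L\to T_L\to0$ shows that $G\cdot L\geq-2$ for all $L\in\cS$. For $L\leq D_1$ it shows that $G\cdot L\geq0$, that is, $M\cdot L\geq d$. We have
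\begin{equation}\label{theta}
\theta=d\deg M+M\cdot D+2N_1-2(d^2+N).
\end{equation}
By Lemma~\ref{delta}, $\deg M\geq q^2+1$. So $\theta\geq(1-o(1))d^3$, and $\deg G\leq(\theta+2N)/d=o(\theta)$.

The index theorem gives $G^2\leq\theta^2/P^2<\theta/2$. Hence \eqref{bog} yields $\theta=O(d^3)$. Since $P^2/d^3\to\infty$, it then yields $\theta\leq(1+o(1))d^3$. By \eqref{theta}, $\deg M\sim d^2$ and $M\cdot D=o(d^3)$. As $M$ is nef, almost all lines satisfy $M\cdot L\leq q/2$, and these lines are invariant. Moreover $M^2\leq(M\cdot P)^2/P^2=o(d^3)$. Finally, $r\to\infty$ by Lemma~\ref{height}.
\end{proof}

We fix this foliation and discard the exceptional lines. Note that $\deg W=o(d^2)$.

\begin{remark}
These numerical properties are not contradictory in themselves. The planes through a line $\Lambda\subset X$ cut out a foliation with $M=dH-q\Lambda$ and $M^2=2q^2+q+1$. All $q^3+q$ lines meeting $\Lambda$ are invariant, but at most $q^2+1$ of them can be pairwise disjoint. So disjointness will have to be used a second time.
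\end{remark}

\subsection{Reduction to two cases}

\begin{definition}
The foliation $\cF$ is \emph{of linear type} if a non-zero covector of degree $o(d)$ annihilates $\ell(x)$ for all $x\in X\setminus Z$. It is \emph{of conic type} if the least degree of a non-zero relation, taken with respect to the height $r$, is $2$.
\end{definition}

\begin{lemma}\label{criterion}
Suppose that $W-(Y_1-Y_2)$ is negligible, where $Y_1$ and $Y_2$ are effective real divisors of degree $o(d^2)$. Then $\cF$ is of linear type.
\end{lemma}
\begin{proof}
We may assume that $Y_1$ and $Y_2$ have no common component. As $M$ is nef, $W\cdot Y_2\leq q\deg Y_2=o(d^3)$. Hence
\[-Y_2^2\leq(Y_1-Y_2)\cdot Y_2\leq o(d^3)+o(d^{3/2})\|Y_2\|,\]
so $Y_2$ is negligible. By Lemma~\ref{negl}(a), so is $W-\lfloor Y_1\rfloor$. By Lemma~\ref{negl}(b), $W+kH$ is effective for some $k=o(d)$. Multiplying $\lambda$ by a section of this class gives a section of $\cK_q^\vee(k)$. It lifts to a covector of degree $k$, because $H^1(X,\cO(k-q))=0$.
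\end{proof}

\begin{theorem}\label{dichotomy}
The foliation $\cF$ is of linear type or of conic type. In the latter case its quadratic relation is given by an element of $\Sym^2V$ of degree $O(t)$, where $t=q/r$.
\end{theorem}
\begin{proof}
Let $e$ be the least degree of a non-zero relation. Suppose first that $e\to\infty$. Apply Lemma~\ref{wronski} with $j=e-1$, so that $n=\binom{j+2}2$ and $c_1(\cE)=-\binom{j+2}3tH$. Divide \eqref{wr} by $S-nj$, which is at least a constant times $j^4$. We find that $W+o(d)H$ is numerically equivalent to an effective real divisor, necessarily of degree $o(d^2)$. So Lemma~\ref{criterion} applies.

Now let $e$ be constant. Write a relation of degree $e$ as a section $\Phi$ of $\Sym^e\cK_t\otimes\cO(\Gamma)$ with no curve of zeros. It is irreducible over $K$. By \eqref{degr} and B\'ezout's theorem, every relation of degree $j<r/e$ is a multiple of $\Phi$. So, for $e\leq j<r/e$,
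\begin{equation}\label{c1}
c_1(\cE)=\binom{j-e+2}2\Gamma-\left(\binom{j+2}3-\binom{j-e+2}3\right)tH,\qquad n=ej+O(1).
\end{equation}
Take $j=e$ in Lemma~\ref{wronski}. Since $\deg(W-H)<0$, we get $r\deg\Gamma=O(d^2)$. By Lemma~\ref{smallmap}, $\Phi$ is given by forms of degree $k=O(t)$, and $\Gamma=kH-Y$ with $Y$ effective and $\deg(rY)=O(rt^2)=o(d^2)$. This finishes the case $e=2$.

If $e=1$, then $\Phi^{(r)}$ is a point of $\ell$. By Lemma~\ref{elem}(a), $x\wedge\Phi^{(r)}$ has no curve of zeros, so $M=H+r\Gamma$. Thus $W-rY$ is a multiple of $H$ of degree $o(d^2)$, and Lemma~\ref{criterion} applies.

Let $e\geq3$. We claim that $k\geq et$. As a polynomial $\Phi(x;\pi)$ in $\pi\in V^*$, the relation is invariant under $\pi\mapsto\pi+\tau x^t$. This holds on $\PP^3$, since $k+et<d$. Write $\Phi=\sum_\alpha x^\alpha\Phi_\alpha(x^t;\pi)$, with all $\alpha_i<t$. Each $\Phi_\alpha(\eta;\pi)$ is invariant under $\pi\mapsto\pi+\tau\eta$. When $\eta$ and $\pi$ are restricted to a $2$-space, it is therefore divisible by $(\eta\wedge\pi)^e$. So its degree in $\eta$ is at least $e$, and the claim follows.

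Now let $j\to\infty$ with $j<r/e$. By \eqref{c1} and the claim, $-r\,c_1(\cE)=\binom{j-e+2}2rY+bH$ with $b\leq O(qj)$. Since $e\geq3$, the number $S-nj$ is at least a constant times $j^2$, and $S=O(S-nj)$. Divide \eqref{wr} by $S-nj$ and add a non-negative multiple of $H$. We find that $W+\kappa rY+o(d)H$ is numerically equivalent to an effective real divisor, where $0\leq\kappa=O(1)$. So Lemma~\ref{criterion} applies once more.
\end{proof}

\section{Foliations of linear type}\label{linear}

In this section we suppose that $\cF$ is of linear type and reach a contradiction. Let $\varphi$ be a primitive covector of degree $k=o(d)$ which annihilates $\ell$. Then $\varphi(x)=0$ on $\PP^3$. On $X$, the product $\varphi\wedge x^q$ is non-zero, since $k<q$. It equals $\ell$ times the equation of an effective divisor $B$ of class $(q+k)H-M$. So
\begin{equation}\label{B}
\deg B=o(d^2),\qquad B\cdot M\sim d^3,\qquad B\cdot L\geq q/2\quad(L\in\cS).
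\end{equation}
Along each component of $B$ the covector $\varphi$ is a multiple of $x^q$. As $k<q$, it vanishes there. We also note the following.
\begin{enumerate}
\item[(U)] Every covector $\varphi'$ of degree $o(d)$ which annihilates $\ell$ is a polynomial multiple of $\varphi$.
\end{enumerate}
Indeed $\varphi\wedge\varphi'$ is $\ell$ times a section of a line bundle of negative degree. So it vanishes on $X$, hence on $\PP^3$.

\begin{lemma}\label{axis}
There are a factorization $q=\rho s$ with $\rho\geq p$ and a primitive decomposable bivector $\Lambda$ of degree $m=o(s)$ such that $\varphi=x\wedge\Lambda^{(\rho)}$. Either $m=0$ and $s=1$, or $\Lambda$ is not a $p$-th power. In particular $k=\rho m+1>2m$.
\end{lemma}
\begin{proof}
On an invariant line, $\partial_v\varphi$ annihilates $\ell$. By (V) it does so everywhere. Hence $\varphi\wedge\partial_v\varphi=J\ell$, with $J$ a section of $\cO_X(2k-2)$. Modulo the equation of $B$, the covector $\varphi$ is locally a multiple of $x^q$, and $\partial_vx^q=0$. So $J$ vanishes on $B-B_{\rm red}$. If $J\neq0$, then Lemma~\ref{negl}(a) gives $B\cdot M\leq2k\deg M+B_{\rm red}\cdot M=o(d^3)$, against \eqref{B}. Thus $J=0$.

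It follows that the covectors $\varphi_id\varphi_j-\varphi_jd\varphi_i$ annihilate $\ell$. By (U) they equal $A_{ij}\varphi$, for a $2$-form $A$ of degree $k-1$. Contracting with $x$ and using $\sum x_id\varphi_i=-\varphi$, we obtain $\varphi=\iota_xA$. In particular $A$ is primitive.

Regard $\varphi$ as an embedding $\cO(-k-1)\to\Omega_{\PP^3}$. Where $\varphi_j\neq0$, some $A_{ij}$ is non-zero, and then the differential of $y=\varphi_i/\varphi_j$ generates this subsheaf. For a function $g$ with $dg\wedge dy=0$ put $g':=dg/dy$; then $dg'\wedge dy=0$ as well. With $\varphi$ normalized by $\varphi_j=1$, the local Wronskians $\varphi\wedge\varphi'\wedge\varphi''$ glue to a section of $\bigwedge^3V^*\otimes\cO(3k-3(k+1))$ outside a subset of codimension two. So they vanish.

Since $A$ is proportional to $\varphi\wedge\varphi'$, it is decomposable and the ratios of its coordinates have zero differential. Hence $A$ is a $p$-th power. Extract as many $p$-th roots as possible, taking $\rho=q$ if $A$ is constant.
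\end{proof}

The line $\Lambda$ meets the plane $x^s$ in the point $w:=\iota_{x^s}\Lambda$, and $x\wedge w^{(\rho)}=\pm\varphi\wedge x^q$ on $X$. Let $B_0$ be the divisorial part of the zero scheme of $w$ on $X$. By Lemma~\ref{elem}(a), $B=\rho B_0$. Hence
\begin{equation}\label{B0}
B_0\cdot M\sim sd^2,\qquad B_0\cdot L\geq s/2\quad(L\in\cS).
\end{equation}
Discard the lines contained in $B_0$. For $L\in\cS$ let $L'^{(\rho)}=L$. For $x\in L$ the line $\Lambda(x)$ meets $L'$. So, modulo $\bigwedge^2L'$, we have $\Lambda|_L=c\,z\otimes\psi$. Here $c\neq0$ is a form on $L$, while $z$ and $\psi$ are nowhere vanishing forms on $L$ with values in $L'$ and $V/L'$. Their degrees add up to $m$. Up to signs,
\begin{equation}\label{online}
w|_L=c\,x^s(\psi)\,z,\qquad \varphi|_L=c^\rho\,x\wedge z^{(\rho)}\wedge\psi^{(\rho)}.
\end{equation}
Call $L$ \emph{stationary} if $m>0$ and the coordinates of $\psi$ are $p$-th powers, constants included.

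\begin{lemma}\label{lin1}
Only $O(d^2)$ lines are not stationary.
\end{lemma}
\begin{proof}
Let $L$ not be stationary. The zeros of $c$ contribute at most $2m$ to $B_0\cdot L$. This is clear if $m=0$. Otherwise $s>1$, so a zero of $x^s(\psi)$ of order $n$ is a zero of order at least $n-1$ of the non-zero Wronskian of $\psi$. By \eqref{online} the contribution is then at most $2\deg c+2\deg\psi$.

Let $x\in L\cap B_0$ with $c(x)\neq0$. Since $\varphi$ vanishes on $B_0$, the point $x$ is a zero of $x\wedge z^{(\rho)}$. All zeros of this form on $L$ are simple, so $B_{\rm red}$ is smooth at $x$ and transversal to $L$. Moreover $x\in Z$. Indeed $\ell=x\wedge(w/b)^{(\rho)}$ for a local equation $b$ of $B_0$, and $w/b$ restricts on $L$ to a regular multiple of $z$.

Thus a general Pl\"ucker coordinate meets $B_0$ at $x$ with at least the multiplicity of $L$. The lines are disjoint, so $\sum_L(B_0\cdot L-2m)\leq B_0\cdot M$, the sum being over the lines that are not stationary. Now use \eqref{B0} and $m=o(s)$.
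\end{proof}

\begin{theorem}\label{nolinear}
The foliation $\cF$ is not of linear type.
\end{theorem}
\begin{proof}
By Lemma~\ref{lin1}, almost all lines are stationary; in particular $m>0$. On such a line the plane $\Pi=\langle L',\psi\rangle$ has zero derivative, so it contains both $\Lambda$ and $\partial_v\Lambda$. Consider the quadratic form $\omega(u):=\partial_u\Lambda\wedge\partial_u\Lambda$ on $V/\langle x\rangle$, of degree $2m-2$ in $x$. By (V), $\omega(v)=0$ on $X$.

The quadratic form $a\mapsto\omega(\iota_\varphi a)$ on $\bigwedge^2V$ has degree $o(d)$. On $X$ it vanishes when $a\wedge\ell=0$, so it is divisible by the linear form $a\wedge\ell$. The quotient has coefficients in a line bundle of negative degree. Therefore $\omega$ vanishes on $\ker\varphi$, so it is a multiple of $\varphi$. Since $2m-2<k$, we get $\omega=0$.

Hence, at the generic point of $\PP^3$, the bivectors $\Lambda,\partial_0\Lambda,\dots,\partial_3\Lambda$ span a totally singular subspace of the Klein quadric. Either all its lines lie in a plane, or it consists of all lines through a point.

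\emph{Suppose they lie in a plane.} This plane is given by a covector $\Pi_0$ of degree at most $2m$. The bivectors $\Lambda$ and $\partial_v\Lambda$ are generically independent on $X$. Otherwise the covectors $\Lambda_ad\Lambda_b-\Lambda_bd\Lambda_a$, of degree $2m-1<k$, would vanish by (U), and $\Lambda$ would be a $p$-th power. So $\Pi=\Pi_0$ on almost all lines, and $\Pi_0^{(\rho)}$ annihilates $\ell$ by (V). By (U) the ratios $\varphi_i/\varphi_j$ are $p$-th powers. Then $A=0$ in the proof of Lemma~\ref{axis}, a contradiction.

\emph{Suppose they are all the lines through a point.} Let $\nu$ be a primitive vector representing it, of degree at most $2m$, and write $\Lambda=\nu\wedge\nu'$. From $\nu\wedge\Lambda=\nu\wedge\partial_i\Lambda=0$ we get $\partial_i\nu\equiv a_i\nu'$ modulo $\nu$. Also $a_i\,\nu'\wedge\partial_j\Lambda=-\nu\wedge\partial_i\partial_j\Lambda$ is symmetric in $i$ and $j$. The trivectors $\nu'\wedge\partial_j\Lambda$ span a space of dimension two, so all $a_i$ vanish. Thus $\nu=\nu_1^{(p)}$. The form $g:=x^{s/p}(\nu_1)$ is non-zero on $X$ by Lemma~\ref{elem}(b).

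Choose $i,j$ so that the exterior product of $\Lambda,\partial_i\Lambda,\partial_j\Lambda$ in $\bigwedge^3(\bigwedge^2V)$ has a coordinate $f\neq0$. We claim that $B_0\leq\dv(fg)$. Let $E$ have multiplicity $n$ in $B_0$. If $g$ does not vanish on $E$, then $w\wedge\nu=\pm g^p\Lambda$ shows that $\Lambda$, hence $f$, vanishes to order at least $n$ along $E$. In any case, by Lemma~\ref{elem}(c) applied to $w$, the three bivectors lie in $\bigwedge^2\cK_s$ modulo $(n-1)E$. If their product vanished to order less than $n-1$, its leading coefficient would represent a plane belonging to both families of the Klein quadric. This is impossible, and the claim follows.

Therefore $B_0\cdot M\leq(s/p+5m)\deg M$. This contradicts \eqref{B0}.
\end{proof}

\section{Foliations of conic type}\label{conic}

Let now $\cF$ be of conic type, with height $r$ and $t=q/r$. Let $\Phi$ be its quadratic relation, of degree $O(t)$. It is non-degenerate. Otherwise it would be a pair of lines conjugate over a separable extension of $K$, and the purely inseparable point $\lambda$ would be the vertex of $\Phi^{(r)}$, against \eqref{degr}.

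\subsection{A family of quadrics}

The identity $\iota_{x^t}\Phi=0$ holds on $\PP^3$. Inverting $\Phi$ and clearing denominators gives a section of $(\Sym^2\cK_t^\vee)(k)$ on $\PP^3$ which vanishes on no surface, with $k=O(t)$. As $H^1(\PP^3,\cO(k-t))=0$, it lifts to a primitive quadratic form $Q$ on $V$ of degree $k$. By construction, $\ell(x)$ is tangent to the quadric $Q^{(r)}$. Let $\Psi$ be the adjugate of $Q$, a quadratic form on $V^*$ of degree $3k$. Put
\[A:=Q^{(r)}(x,x),\qquad \Delta:=\Psi(x^t,x^t),\qquad a:=\deg A=rk+2.\]
The form $\Delta$, of degree $2t+3k$, is the determinant of $Q|_{\cK_t}$.

\begin{lemma}\label{square}
We have $a=O(t)$, hence $k=o(t)$. The polynomial $A\Delta$ is a non-zero square. Moreover $A=A_1A_2^2$, where $A_1$ is square-free and prime to $A_2$, and $\deg A_2\leq2k$. In particular $A_1$ divides $\Delta$.
\end{lemma}
\begin{proof}
The binary form
\begin{equation}\label{web}
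u\longmapsto Q^{(r)}(x,x)\,Q^{(r)}(u,u)-Q^{(r)}(x,u)^2
\end{equation}
on $\cK_q/\langle x\rangle$ has determinant $A\Delta^r$ and vanishes at $v$. So $A\Delta^r$ is a square in $K$.

Let $Y$ be the divisorial part of the zero scheme of $Q|_{\cK_t}$ on $X$. It lies on two coprime surfaces of degree $k+2t$, so $\deg Y=O(t^2)$. Along a curve $E\subset X$, divide $Q|_{\cK_t}$ by the equation of $Y$. Then $A$ becomes a polynomial of degree at most two in the \'etale coordinates $\xi_i/\xi_j$. Its coefficients are $p$-th powers, not all zero on $E$. So it has order at most $2$ along $E$. If the conic is non-degenerate along $E$, that order is at most $1$ and even, hence zero. Therefore
\[\dv A-rY\leq2(\dv\Delta-3Y).\]
Taking degrees gives $(r-6)k=O(t)$, which proves the first claim.

Now $A\Delta$ has even degree less than $d$, and it is a square on $X$. So it is the square of a form. The Hessian matrix of $A$ is $2Q^{(r)}$. As $Q$ is primitive, $A$ has no triple factor. A double factor of $A$ divides all $2\times2$ minors of $Q$.
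\end{proof}

Discard the lines on which $A\Delta$ vanishes. For $L\in\cS$ let $L'^{(r)}=L$, and let $L'^\perp\subset V^*$ be the annihilator of $L'$. For $x\in L$, the form $Q|_{L'}$ has rank at most one. By Jacobi's identity, so has $\Psi|_{L'^\perp}$. Thus, on $L$,
\[Q|_{L'}=c\,(z\wedge\cdot)^2,\qquad \Psi|_{L'^\perp}=h\,(\psi\wedge\cdot)^2.\]
Here $c$ and $h$ are forms on $L$, while $z$ and $\psi$ are nowhere vanishing forms with values in $L'$ and $L'^\perp$. We have $\deg c+2\deg z=k$ and $\deg h+2\deg\psi=3k$, and
\begin{equation}\label{AD}
A|_L=c^r\,(z^{(r)}\wedge x)^2,\qquad \Delta|_L=h\,(\psi\wedge x^t)^2.
\end{equation}
Call $L$ \emph{stationary} if $k>0$ and the coordinates of $\psi$ are $p$-th powers, constants included.

\begin{lemma}\label{con1}
At most $4\deg M$ lines are not stationary.
\end{lemma}
\begin{proof}
Let $L$ not be stationary. We claim that $r\deg c\leq12k$. This is clear if $k=0$. Otherwise $t>1$, and the Wronskian of $\psi$ bounds the multiple zeros of $\psi\wedge x^t$, as in Lemma~\ref{lin1}. So the orders of $\Delta|_L$ at the zeros of $c$ add up to at most $\deg h+2\deg c+4\deg\psi\leq8k$. Since $A$ divides $\Delta A_2^2$, the claim follows from \eqref{AD}.

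The zeros of $z^{(r)}\wedge x$ on $L$ are simple, and there are $(a-r\deg c)/2\geq a/4$ of them. They all belong to $Z$. Indeed, near a point outside $Z$, equation \eqref{immersion} shows that $\lambda$ and $d\lambda/dy$ meet in a regularly varying point of $\ell$ different from $x$. This is the point of contact of $\ell$ with $Q^{(r)}$, because $\Phi^{(r)}(\lambda,\lambda)=\Phi^{(r)}(\lambda,d\lambda/dy)=0$. On $L$ it is therefore $z^{(r)}$.

The curve $A=0$ contains at most $a\deg M$ points of $Z$, as one sees from a general Pl\"ucker coordinate. Since the lines are disjoint, the lemma follows.
\end{proof}

\subsection{Stationary lines}

By Lemma~\ref{con1}, almost all lines are stationary. So $k\geq1$. As $k=o(t)$, we have $t\to\infty$ and $r<q$. By \eqref{lower} and Theorem~\ref{exist},
\begin{equation}\label{big}
\delta(\cF)\geq(1-o(1))\,td^2.
\end{equation}
We shall contradict this inequality.

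\begin{lemma}\label{hess}
There is a point of $\PP^3$ at which $\det Q\neq0$, $\Delta=0$, $d\Delta\neq0$, and the Hessian of $\Delta$ is non-degenerate on $\ker(d\Delta)/\langle x\rangle$.
\end{lemma}
\begin{proof}
If $\det Q=0$, then $\Psi$ has rank one, and $\Delta$ is a square times a form of degree at most $3k$. This is impossible, as $\deg A_1\geq(r-4)k$. So $\det Q\neq0$.

The form \eqref{web} is a section of $(\Sym^2\Omega_X)(2a)$ with non-zero determinant. Its divisor on the threefold of tangent directions consists of the graphs of $\cF$ and of a second foliation $\cF_2$, together with the pull-back of a divisor $Y_1$ of $X$. Comparing classes,
\[M+M_2+Y_1=(2d+2a-4)H.\]
Let $Y_0$ be the divisorial part of the zero scheme of the adjugate of $Q|_{\cK_t}$ on $X$. Then $Y_0\leq\dv\det Q$, and we claim that $Y_1=rY_0$. Otherwise, along some curve $E$, the linear form $x$ would divide a non-zero dual conic defined over $\FF(E)^r$. As $p$ is odd, this contradicts Lemma~\ref{elem}(a). Hence $\deg Y_1=o(d^2)$ and $M\cdot Y_1=o(d^3)$, while $Y_1^2\leq o(d^3)$ by the index theorem. It follows that
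\begin{equation}\label{M2}
\deg M_2\sim d^2,\qquad M\cdot M_2\sim2d^3,\qquad M_2^2\leq o(d^3).
\end{equation}

Suppose that the conic $\Phi^{(r)}$ is defined over $K^\rho$, where $\rho\leq q$ is a power of $p$. Then both foliations have height at least $\rho$, since a simple root of a quadratic equation lifts uniquely modulo $\tau^\rho$. So $\cF_2$ has height at least $r$, and the ratios of the coordinates of $\Phi$ are not all in $K^p$.

Assume that $\cF_2$ has height greater than $r$. Apply its homomorphism $T_\tau$ to the equation saying that its tangent line lies on $\Phi^{(r)}$, and take the coefficient of $\tau^r$. We find that $\partial_{v_2}\Phi$ is a relation for $\cF_2$. By \eqref{degr} and B\'ezout's theorem, it is proportional to $\Phi$. So some covector $\Phi_id\Phi_j-\Phi_jd\Phi_i$, of degree $o(d)$ and non-zero on $T_X$, annihilates the tangent lines of $\cF_2$. Then $(q+o(d))H-M_2$ is effective. Intersecting with $M$ contradicts \eqref{M2}.

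Thus $\cF_2$ has height $r$, and by \eqref{lower} and \eqref{M2} it satisfies \eqref{big} too. Lemma~\ref{delta}, applied to \eqref{web}, now gives $a\geq(1-o(1))t$. Each factor of $A_1$ has odd multiplicity in $\Delta$, and $\deg\Delta\sim2t$. So those of multiplicity one have total degree at least $(1/3-o(1))t>4k$. One of them does not divide $\det Q$. At a general zero of that factor, $\Delta$ is a unit times $A$. There the Hessian of $\Delta$ on $\ker(d\Delta)/\langle x\rangle$ is a non-zero multiple of the form induced by $Q^{(r)}$ on $x^\perp/\langle x\rangle$, which is non-degenerate.
\end{proof}

Over an algebraic closure of $\FF(x_0,\dots,x_3)$, let $\cQ\cong\PP^1\times\PP^1$ be the quadric $\Psi(\psi,\psi)=0$. Let $\cV$ be the irreducible variety of pairs $(\psi,\pi)\in V^*\times V^*$ with $\Psi(\psi,\psi)=\Psi(\psi,\pi)=0$. A multihomogeneous form $\Xi(x;\psi,\pi)$ is called \emph{small} if it has degree $O(k)$ in $x$ and bounded degree in $\psi$ and $\pi$. We evaluate it on a line $L\in\cS$ by putting $\psi=\psi(x)$ and $\pi=x^t$.

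\begin{lemma}\label{generic}
A small form which vanishes on a large set of lines vanishes on $\cV$.
\end{lemma}
\begin{proof}
Let $\sigma\in\bigwedge^2V^*$ represent $L'^\perp$. Where $\Delta\neq0$, the covector $\psi(x)$ is a non-zero multiple of $\iota_{\Psi x^t}\sigma$. Substitute this expression and $\pi=x^t$ in $\Xi$. We obtain a form of bounded degree in $\sigma$, with coefficients of degree $O(t)$. Raise the coefficients to the $r$-th power and evaluate at $\ell$. The result is a section of a line bundle of degree $O(d^2)$, so it is zero by (V).

We have thus found a relation of bounded degree, which must be a multiple of $\Phi$. This means that, for general $x\in X$, the form $\Xi(x;\psi,x^t)$ vanishes on the whole conic $\Psi(\psi,\psi)=\Psi(\psi,x^t)=0$.

Suppose that $\Xi$ does not vanish on $\cV$. Take the resultant, with respect to $\psi$, of $\Xi$, $\Psi(\psi,\psi)$, $\Psi(\psi,\pi)$ and a general constant linear form. It is a non-zero form $G(x;\pi)$, of degree $O(k)=o(t)$ in $x$ and of bounded degree in $\pi$. But $G(x;x^t)=0$ on $X$, against Lemma~\ref{elem}(b).
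\end{proof}

\begin{theorem}\label{noconic}
The foliation $\cF$ is not of conic type.
\end{theorem}
\begin{proof}
For $(\psi,\pi)\in\cV$ define linear and quadratic forms in $u\in V$ by
\begin{align*}
\alpha(u)&:=(\partial_u\Psi)(\psi,\psi),&\beta(u)&:=(\partial_u^2\Psi)(\psi,\psi),\\
\dot\alpha(u)&:=2(\partial_u\Psi)(\psi,\pi),&\dot\beta(u)&:=2(\partial_u^2\Psi)(\psi,\pi).
\end{align*}
The dot is the derivative as $\psi$ moves on $\cQ$ in the direction $\pi$. By Euler's formula, $\alpha$ and $\dot\alpha$ vanish at $x$, and $\beta$ is defined on $\ker\alpha/\langle x\rangle$. At the point of Lemma~\ref{hess}, with $\psi=x^t$, the forms $\alpha$ and $\beta$ are the differential and the Hessian of $\Delta$. So, for general $\psi\in\cQ$, we have $\alpha\neq0$ and $\beta$ is non-degenerate on $\ker\alpha/\langle x\rangle$.

On a stationary line, $\Psi(\psi,\cdot)$ vanishes on the constant space $L'^\perp$, and $\psi$ has zero derivative. Differentiating twice along the line gives
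\begin{equation}\label{four}
\alpha(v)=\dot\alpha(v)=\beta(v)=\dot\beta(v)=0.
\end{equation}
We claim that there is a non-zero form $\Theta$ on $V/\langle x\rangle$, of bounded degree and with coefficients of degree $O(k)$, such that $\Theta(v)=0$ on almost all lines. Let $u\in V/\langle x\rangle$ be the cross product of $\alpha$ and $\dot\alpha$. Its coordinates are small forms.

Suppose first that $u=0$ on $\cV$. Then the rational map $\psi\mapsto\langle\alpha\rangle$ on $\cQ$ has zero differential. It is given by forms of bidegree $(2,2)$ and $p\geq3$, so it is constant. Its value is a covector $\Theta$ of degree $O(k)$, whose coordinates are minors in the coefficients of $\Psi$ and of the $\partial_i\Psi$. By Lemma~\ref{generic}, $\alpha\neq0$ on almost all lines. So $\Theta(v)=0$ on them, by \eqref{four}.

Suppose now that $u\neq0$ on $\cV$. By Lemma~\ref{generic} and \eqref{four}, $u$ is a non-zero multiple of $v$ on almost all lines. By Lemma~\ref{generic} again, $\beta(u)=\dot\beta(u)=0$ on $\cV$. So $\langle u\rangle$ is one of the two isotropic directions of $\beta$ in $\ker\alpha/\langle x\rangle$, and it does not depend on $\pi$. We obtain a rational map $\gamma\colon\psi\mapsto\langle u\rangle$ from $\cQ$ to the plane $\PP(V/\langle x\rangle)$, and $\dot\alpha(u)=\dot\beta(u)=0$ for every direction $\pi$. Differentiating $\alpha(u)=\beta(u)=0$ shows that $\dot u$ lies in $\ker\alpha$ and is $\beta$-orthogonal to $u$. Hence $\dot u\in\langle u\rangle$, that is, $\gamma$ has zero differential.

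If $\gamma$ were dominant, its degree would be at least $p^2\geq9$. On a dense open subset of $\cQ$, however, its fibre over $\langle u\rangle$ is defined by the vanishing of the form $(\partial_u\Psi)|_\cQ$ and of its first derivatives. These equations have bidegree at most $(2,2)$, so the generic fibre has length at most $8$. Therefore the image of $\gamma$ lies on a curve, whose degree is bounded.

An equation $\Theta$ of such a curve is found by requiring $\Theta(u)$ to lie in the ideal of $\cV$, which is generated by $\Psi(\psi,\psi)$ and $\Psi(\psi,\pi)$. This is a linear system of bounded size with entries of degree $O(k)$. By Cramer's rule it has a solution of degree $O(k)$. The claim is proved.

By (V), $\Theta(v)=0$ on $X$. The coefficients of $\Theta$ have degree less than $q$, so $\Theta$ is not divisible by $x^q$ on $X$. It thus defines a non-zero section of $(\Sym^e\Omega_X)(m)$, with $m=O(k)$, which vanishes on $\cF$. Lemma~\ref{delta} gives $\delta(\cF)=O(kd^2)=o(td^2)$, against \eqref{big}.
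\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}

If $\mu(q)/q^2$ were unbounded for odd $q$, then Theorem~\ref{exist} would provide a sequence of foliations. By Theorem~\ref{dichotomy}, a subsequence would be of linear type or of conic type. Theorems~\ref{nolinear} and~\ref{noconic} exclude both. So $\mu(q)\leq Cq^2$. The lower bound $\mu(q)\geq q^2+1$ is in \cite{ACE}. \qed

\section{Higher rank and the case $q$ even}\label{last}

Corollary~\ref{cor} follows by a standard count. Let $v_n=(q^{n+1}+1)(q^n-1)/(q-1)$ be the number of points of $\cQ^-(2n+1,q)$, and let $\mu_n$ be the largest size of a partial ovoid. Let $n\geq3$. Each point is collinear with $qv_{n-1}$ others. The points of a partial ovoid that are collinear with a given point project injectively onto a partial ovoid of $\cQ^-(2n-1,q)$. Hence $\mu_n\,qv_{n-1}\leq v_n\mu_{n-1}$. As $\mu_2=\mu(q)$, we obtain
\[\mu_n\leq\frac{v_n}{q^{n-2}v_2}\,\mu(q)\leq\frac43\,q^{n-2}\mu(q).\]

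We have not proved Theorem~\ref{main} for even $q$. Section~\ref{conic} needs $p$ to be odd from its first step: in characteristic $2$ a smooth conic of lines is not the set of tangents to a smooth conic, so the quadrics $Q$ are not available. Whether $\mu(2^h)=O(4^h)$ remains open.

\begin{thebibliography}{99}
\bibitem{ACE} A. Aguglia, A. Cossidente, G.L. Ebert, Complete spans on Hermitian varieties, \emph{Des. Codes Cryptogr.} 29 (2003), 7--15.
\bibitem{BDKNPR} A. Brosowsky, H. Du, M. Krishna, S. Nair, J. Page, T. Ryan, Maximal skew sets of lines on a Hermitian surface and a modified Bron--Kerbosch algorithm, arXiv:2211.16580.
\bibitem{Cool} K. Coolsaet, Some large partial ovoids of $Q^-(5,q)$, for odd $q$, \emph{Des. Codes Cryptogr.} 72 (2014), 119--128.
\bibitem{DKMS} J. De Beule, A. Klein, K. Metsch, L. Storme, Partial ovoids and partial spreads in Hermitian polar spaces, \emph{Des. Codes Cryptogr.} 47 (2008), 21--34.
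\bibitem{Har} R. Hartshorne, Generalized divisors on Gorenstein curves and a theorem of Noether, \emph{J. Math. Kyoto Univ.} 26 (1986), 375--386.
\bibitem{ISX} F. Ihringer, P. Sin, Q. Xiang, New bounds for partial spreads of $H(2d-1,q^2)$ and partial ovoids of the Ree--Tits octagon, \emph{J. Combin. Theory Ser. A} 153 (2018), 46--53.
\bibitem{Lan} A. Langer, Semistable sheaves in positive characteristic, \emph{Ann. of Math.} 159 (2004), 251--276.
\bibitem{Laz} R. Lazarsfeld, Lectures on linear series, in: \emph{Complex Algebraic Geometry}, IAS/Park City Math. Ser. 3, Amer. Math. Soc., 1997, 161--219.
\bibitem{Lew} M. Lewko, A Szemer\'edi--Trotter theorem in arbitrary fields, arXiv:2609.27023.
\bibitem{MR} V.B. Mehta, A. Ramanathan, Homogeneous bundles in characteristic $p$, in: \emph{Algebraic Geometry -- Open Problems}, Lecture Notes in Math. 997, Springer, 1983, 315--320.
\bibitem{Miy} Y. Miyaoka, The maximal number of quotient singularities on surfaces with given numerical invariants, \emph{Math. Ann.} 268 (1984), 159--171.
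\bibitem{Per} J.V. Pereira, Vector fields, invariant varieties and linear systems, \emph{Ann. Inst. Fourier} 51 (2001), 1385--1405.
\bibitem{SB} N.I. Shepherd-Barron, Unstable vector bundles and linear systems on surfaces in characteristic $p$, \emph{Invent. Math.} 106 (1991), 243--262.
\bibitem{SV} K.-O. St\"ohr, J.F. Voloch, Weierstrass points and curves over finite fields, \emph{Proc. London Math. Soc.} 52 (1986), 1--19.
\bibitem{Van} F. Vanhove, The maximum size of a partial spread in $H(4n+1,q^2)$ is $q^{2n+1}+1$, \emph{Electron. J. Combin.} 16 (2009), N13.
\end{thebibliography}
\end{document}
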